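\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{The critical stochastic heat equation with long-range noise at fixed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semilinear stochastic heat equation in dimension $d\ge3$, driven by a noise that is white in time and has the scaling-critical spatial covariance $|x|^{-2}$. Dunlap, Hairer and Li analysed this equation with the noise mollified and attenuated by a logarithmic factor. We remove the attenuation. If the nonlinearity $\sigma$ has a zero, has slopes at $\pm\infty$, and has Lipschitz constant below a fixed threshold, then the mollified solutions converge to a process of signed measures. The limit is scale invariant and, in general, nonlinear and non-Gaussian. It solves the critical equation with a piecewise linear coefficient that retains only the extreme zeros and the asymptotic slopes of $\sigma$. For nonnegative solutions we prove convergence to the Mueller--Tribe process for every Lipschitz constant and every asymptotic slope below $(d-2)/2$.
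\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our subject is the scalar equation
\begin{equation}\label{eq:formal}
\dd u_t=\tfrac12\Delta u_t\,\dd t+\sigma(u_t)\,\dd W_t\qquad\text{on }\R^d,\quad d\ge3,
\end{equation}
where $\dd W$ is a Gaussian noise, white in time, with spatial covariance $|x|^{-2}$. Diffusive rescaling leaves the equation formally unchanged, so the noise acts with the same strength on every scale. Already for linear $\sigma$ the solution is a singular measure \cite{MT04}. For nonlinear $\sigma$, neither $\sigma(u)$ nor its product with the noise has a classical meaning.

Dunlap, Hairer and Li \cite{DHL25} mollified the noise on the scale $\rho^{1/2}$ and divided it by $\sqrt{\log\rho^{-1}}$. They identified the limiting one-point law through a forward-backward SDE. In that regime the noise disappears from spatial averages of the solution, so the meaning of \eqref{eq:formal} itself was left open. We show here that the mollified equation has a limit without any attenuation, and we identify the equation that this limit solves.

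We now give the precise setting. Write $G_t$ for the heat kernel of $\frac12\Delta$, and $\G_tf=G_t*f$. Fix a probability density $\phi\le AG_1$, where $A<\infty$, and put $\phi_\rho=\rho^{-d/2}\phi(\rho^{-1/2}\,\cdot)$ and $W^\rho=\phi_\rho*W$. The choice made in \cite{DHL25} is $\phi=G_1$. For $u_0\in L^\infty(\R^d)$ and $\rho\in(0,1]$, let $u^\rho$ be the mild It\^o solution of
\begin{equation}\label{eq:main}
\dd u^\rho_t=\tfrac12\Delta u^\rho_t\,\dd t+\sigma(u^\rho_t)\,\dd W^\rho_t,\qquad u^\rho_0=u_0 .
\end{equation}
Our standing assumption is
\begin{equation}\label{eq:assumption}
\sigma\colon\R\to\R\text{ is Lipschitz},\qquad \sigma^{-1}(0)\neq\emptyset,\qquad \beta_\pm:=\lim_{v\to\pm\infty}\frac{\sigma(v)}v\text{ exist}.
\end{equation}
Let $z_-=\inf\sigma^{-1}(0)$ and $z_+=\sup\sigma^{-1}(0)$, and define
\begin{equation}\label{eq:sigmainf}
\sigma_\infty(v)=\beta_+(v-z_+)^+-\beta_-(v-z_-)^- .
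\end{equation}
If $z_\pm$ is infinite, then $\beta_\pm=0$ and the corresponding term is omitted. Formula \eqref{eq:sigmainf} also makes sense for a signed Radon measure $v$: we identify constants with multiples of Lebesgue measure and use the Jordan decomposition. Our main result is the following.

\begin{thm}\label{thm:main}
There is $\lambda=\lambda(d,A)>0$ with the following property. Suppose that $\sigma$ satisfies \eqref{eq:assumption} and $\Lip(\sigma)\le\lambda$. For every $u_0\in L^\infty(\R^d)$ there is an adapted, vaguely continuous process $(u_t)_{t\ge0}$ of signed Radon measures such that
\begin{equation}\label{eq:convergence}
\lim_{\rho\downarrow0}\E\sup_{t\le T}|u^\rho_t(\varphi)-u_t(\varphi)|^2=0\qquad\text{for all }T<\infty,\ \varphi\in C_c^\infty(\R^d).
\end{equation}
The limit does not depend on $\phi$, and it depends on $\sigma$ only through $\sigma_\infty$. It satisfies
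\begin{equation}\label{eq:limit}
u_t(\varphi)=u_0(\varphi)+\frac12\int_0^tu_s(\Delta\varphi)\,\dd s+\int_0^t\langle\varphi\,\sigma_\infty(u_s),\dd W_s\rangle,
\end{equation}
where the last term is a square-integrable It\^o integral.
\end{thm}

\begin{rem}
Let $U$ solve \eqref{eq:main} with the fixed noise $W^1$ and the initial condition $u_0(\rho^{1/2}\,\cdot)$. Then $u^\rho_t(x)$ and $U_{t/\rho}(\rho^{-1/2}x)$ have the same law as processes. Theorem~\ref{thm:main} is therefore a large-scale limit theorem for a single SPDE, in which no coefficient is tuned.
\end{rem}

\begin{rem}
The constant $\lambda$ is small, and we have not tried to estimate it. The theorem constructs a canonical solution of \eqref{eq:limit}. It does not assert uniqueness among all weak solutions of that equation.
\end{rem}

The form of $\sigma_\infty$ can be guessed from \cite{DHL25}. The decoupling function found there formally solves $\partial_qJ=\frac12J^2\partial_v^2J$, and removing the attenuation amounts to running this equation for a time of order $\log\rho^{-1}$. The function $\sigma_\infty$ is a stationary solution. This is only a heuristic, because the forward-backward SDE does not describe \eqref{eq:main} at fixed coupling, and we make no use of it.

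The closest earlier results are the construction of the linear process by Mueller and Tribe \cite{MT04}, studied further in \cite{KT24}, and the attenuated limits of \cite{DHL25}. Semilinear equations in the plane have been treated at weak coupling, for short-range noise in \cite{DGu22,DGr23} and for critical long-range noise in \cite{CD26}. The critical stochastic heat flow \cite{CSZ23} is non-Gaussian, but it is linear in the initial data. For covariances decaying faster than $|x|^{-2}$, the large-scale fluctuations at small coupling are Gaussian \cite{GHL25}. Critical equations of Burgers type have been treated at fixed coupling in \cite{CMT25,CKM26}, and their limits are Gaussian as well. We know of no earlier convergence result for \eqref{eq:main} with a general nonlinear $\sigma$.

\subsection{Properties of the limit}

\begin{prop}\label{prop:properties}
In the setting of Theorem~\ref{thm:main}, let $u$ and $u'$ be the limits started from $u_0$ and $u_0'$.
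\begin{enumerate}
\item For $a>0$, the process $u_{at}(a^{1/2}\,\cdot)$, rescaled as a density, has the law of the limit started from $u_0(a^{1/2}\,\cdot)$.
\item We have $\E(u_t-u'_t)^\pm\le\G_t(u_0-u_0')^\pm$ as measures.
\item For every unit ball $B$ and every $\tau\in(0,1]$,
\[
\int_0^1\E|u_t-u'_t|(B)\,\dd t\le C\tau^{1/4}\|u_0-u_0'\|_\infty+C\tau^{-1/100}\|\G_\tau(u_0-u_0')\|_\infty .
\]
\end{enumerate}
\end{prop}

By (2), a solution with constant initial value $c$ stays on the same side of each zero of $\sigma$. Its first Wiener chaos is then $\sigma_\infty(c)\int_0^t\G_{t-s}\dd W_s$. Hence different functions $\sigma_\infty$ give different limits. If $c>z_+$ and $\beta_+\ne0$, then $u_t-z_+$ is nonnegative and nondegenerate, so it is not Gaussian.

Property (3) shows that the positive and negative parts of the solution interact. Take $\sigma(v)=\beta|v|$ with $0<\beta\le\lambda$, and $u_0(x)=\sin(kx_1)$. By (3), the solution tends to zero in total variation as $k\to\infty$. Suppose instead that $u_0^+$ and $u_0^-$ evolved separately under the linear equations with couplings $\beta$ and $-\beta$. Their difference would have first chaos $\beta\int_0^t\G_{t-s}[\G_s|u_0|\,\dd W_s]$, which does not tend to zero. So the limit is not a superposition of linear solutions: the two phases annihilate each other where they meet.

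The assumption that $\sigma$ has a zero cannot be dropped. The next statement applies to the family $\sqrt{\alpha+\beta v^2}$ of \cite[Proposition~1.4]{DHL25} whenever $\alpha,\beta>0$.

\begin{prop}\label{prop:nozero}
Let $\sigma$ be Lipschitz with $\sigma(v)\ge c(1+|v|)$ for some $c>0$. For $t>0$ and $0\le\varphi\in C_c^\infty$ with $\varphi\neq0$, there is $c'>0$ such that $\operatorname{Var}u^\rho_t(\varphi)\ge c'\log\rho^{-1}$ for all small $\rho$.
\end{prop}

\subsection{Nonnegative solutions and the Mueller--Tribe process}

For $0\le\beta<(d-2)/2$, the Wiener chaos series of \eqref{eq:formal} with $\sigma(v)=\beta v$ converges in $L^2(\Omega)$ when tested against $C_c$ functions \cite[Lemmas~3 and~5]{MT04}. Its sum $Z^\beta$ is the Mueller--Tribe process. For $\beta>(d-2)/2$ the series diverges in $L^2$. When the solution has one sign, we need no smallness assumption.

\begin{thm}\label{thm:MT}
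Let $\sigma$ be Lipschitz on $[0,\infty)$, with arbitrary Lipschitz constant. Suppose that $\sigma(0)=0$, that $\sigma>0$ on $(0,\infty)$, and that $\sigma(v)/v\to\beta<(d-2)/2$ as $v\to\infty$. If $0\le u_0\in L^\infty$, then $u^\rho_t(\varphi)\to Z^\beta_t(\varphi)$ in $L^1(\Omega)$ for all $t>0$ and $\varphi\in C_c^\infty$, where $Z^\beta$ is started from $u_0$.
\end{thm}

\subsection{Proof strategy and organization of the paper}

The difference of two solutions of \eqref{eq:main} solves a linear equation $\dd w=\frac12\Delta w\,\dd t+bw\,\dd W^\rho$, where $b$ is bounded and adapted but otherwise unknown. A Gr\"onwall argument for this equation is useful only if $\Lip(\sigma)^2\log\rho^{-1}$ is bounded. We replace it by a smoothing estimate, Proposition~\ref{prop:smoothing}, which holds on every scale uniformly in $\rho$. It says that oscillations of $w$ are damped, so that $|w|$ is controlled by local averages of $w$. We prove it by induction from the scale $\rho$ upwards. The constants do not deteriorate because $|w|$ is a subsolution.

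The smoothing estimate has two consequences. First, the regions where $u^\rho$ lies above and below a zero of $\sigma$ overlap very little. Second, an error in the noise coefficient is amplified by only a small power of the cutoff scale. We then average out all the noise below a scale $r$. The averaged solution solves the equation with coefficient $\sigma_\infty$, up to an error governed by the overlap. This error is polynomially small in $r$, which beats the amplification.

Several ingredients are borrowed. The subsolution property is Kato's inequality, proved as in \cite{YW71,DP93}. The smoothing estimate has the form of a Doeblin--Fortet inequality \cite{DF37}, and induction over scales is familiar from homogenization \cite{AL87}. Conditioning on the large-scale noise goes back to Kahane \cite{Kah85}. The Gaussian decomposition of $|x|^{-2}$ is used in \cite{DHL25}, and Malliavin derivative bounds for this kind of equation are used in \cite{GHL25,DHL25}.

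Section~\ref{sec:integral} contains integral estimates and moment bounds, and Section~\ref{sec:smoothing} the smoothing estimate. In Section~\ref{sec:effective} we identify the effective nonlinearity, and in Section~\ref{sec:turnoff} we remove the small-scale noise. Theorem~\ref{thm:main} and Propositions~\ref{prop:properties} and~\ref{prop:nozero} are proved in Section~\ref{sec:proof}. Theorem~\ref{thm:MT} is proved in Section~\ref{sec:MT}.

\subsection{Notation}

We write $v^\pm=\max(\pm v,0)$ and fix $\delta=1/100$. Random fields are predictable and, unless stated otherwise, defined for $t\in[0,1]$. We let $\|f\|_{p,q}$ be the $L^q(0,1)$ norm of $t\mapsto\operatorname{ess\,sup}_x\|f_t(x)\|_{L^p(\Omega)}$, and we abbreviate $\|f\|=\|f\|_{2,2}$. For $\tau\in(0,1]$, set
\[
[f]_\tau=\sup_{0<\ell\le\tau}(\ell/\tau)^\delta\,\bigl\|\G_\ell|f|\bigr\| .
\]
Since $\|\G_\ell|f|\|$ is nonincreasing in $\ell$, we have, for $\ell>0$ and $\tau\le\theta$,
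\begin{equation}\label{eq:norms}
\bigl\|\G_\ell|f|\bigr\|\le(1\vee\tau/\ell)^\delta[f]_\tau,\qquad [f]_\theta\le[f]_\tau\le(\theta/\tau)^\delta[f]_\theta,\qquad[\G_\ell f]_\tau\le[f]_\tau\le\|f\|.
\end{equation}
In Sections~\ref{sec:integral} and~\ref{sec:smoothing}, constants depend only on $d$ and $A$. Later they may also depend on $\sigma$, on $\|u_0\|_\infty$ and on test functions. We decrease $\lambda$ finitely many times, always by an amount depending only on $d$ and $A$.

\section{Integral estimates and moment bounds}\label{sec:integral}

With $c_d=(4\pi)^{d/2}/4$, we have
\[
c_d\int_r^\infty\nu^{d/2-2}G_{2\nu}(x)\,\dd\nu=\frac{1-\e^{-|x|^2/(4r)}}{|x|^2},
\]
which equals $|x|^{-2}$ when $r=0$. We may therefore realize $W$ from a white noise $\xi$ in the variables $(t,\nu,y)\in(0,\infty)^2\times\R^d$, by setting
\begin{equation}\label{eq:xi}
\langle\mu,\dd W_t\rangle=c_d^{1/2}\iint\nu^{d/4-1}\G_\nu\mu(y)\,\xi(\dd t,\dd\nu,\dd y).
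\end{equation}
Let $W^{0,r}$ be obtained by restricting this integral to $\nu>r$, and let $W^{\rho,r}=\phi_\rho*W^{0,r}$. For $m\in(0,1]$, we call $V$ a \emph{noise of scale $m$} if $V=W^{\rho,r}$ with $\rho+r\ge m$. Its spatial covariance satisfies
\begin{equation}\label{eq:covariance}
0\le R^V(x)\le\frac C{|x|^2+m}\le C\int_m^\infty\nu^{d/2-2}G_{2\nu}(x)\,\dd\nu .
\end{equation}
In the other direction, Jensen's inequality shows that the covariance $R^\rho$ of $W^\rho$ satisfies
\begin{equation}\label{eq:covlower}
R^\rho(x)\ge(|x|^2+C\rho)^{-1}.
\end{equation}
Since $R^V$ is bounded, all the equations below with Lipschitz coefficients have unique mild solutions. For fixed $m$ these have finite moments, uniformly in $x$; see \cite{Dal99}. In particular, every norm that we absorb into the left side of an inequality is finite.

For $\theta\in(0,1]\cup\{\infty\}$, define the damped stochastic convolution
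\[
I_\theta f(t)=\int_0^t\e^{-(t-s)/\theta}\G_{t-s}[f_s\,\dd V_s].
\]

\begin{lem}\label{lem:conv}
Let $V$ be a noise of scale $m$, let $0<\tau\le\theta\wedge1$, and let $\ell\ge0$. Then
\[
\|\G_\ell I_\theta f\|\le C\Bigl\{\Bigl(\frac\tau{\ell+m}\Bigr)^\delta+\Bigl(\log\frac{\e(\theta\wedge1)}\tau\Bigr)^{1/2}\Bigr\}[f]_\tau .
\]
The bound remains true after either of the following changes, made on both sides:
\begin{enumerate}
\item[(a)] $\|\cdot\|$ is replaced by $\|\cdot\|_{4,\infty}$;
\item[(b)] $\delta$ is replaced by $1/8$, the field $f$ depends on a further parameter in a $\sigma$-finite measure space $\mathfrak A$, and $L^2(\Omega)$ is replaced by $L^2(\Omega\times\mathfrak A)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the identity
\begin{equation}\label{eq:gauss}
G_s(x-x')G_\nu(x'-y)=G_{s+\nu}(x-y)G_\mu(x'-\bar x),\qquad\mu=\frac{s\nu}{s+\nu},\quad\bar x=\frac{\nu x+sy}{s+\nu}.
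\end{equation}
Together with \eqref{eq:covariance}, it bounds the quadratic variation rate of $\G_s[f\,\dd V](x)$ by
\[
C\int_m^\infty\nu^{d/2-2}\int G_{s+\nu}(x-y)^2\bigl(\G_\mu|f|(\bar x)\bigr)^2\,\dd y\,\dd\nu .
\]
We have $\int G_{s+\nu}^2=C(s+\nu)^{-d/2}$. In each version of the norms, the Burkholder--Davis--Gundy and Minkowski inequalities therefore give
\[
\|\G_\ell I_\theta f\|^2\le C\int_0^1\e^{-2s/\theta}\Phi(s+\ell)\,\dd s,\qquad\Phi(s)=\int_m^\infty\frac{\nu^{d/2-2}}{(s+\nu)^{d/2}}\bigl\|\G_\mu|f|\bigr\|^2\,\dd\nu .
\]
Since $\mu\ge(s\wedge\nu)/2$, \eqref{eq:norms} gives $\|\G_\mu|f|\|\le C(1\vee\tau/s)^\delta(1\vee s/\nu)^\delta[f]_\tau$. As $2\delta<d/2-1$, it follows that
\[
\Phi(s)\le C(1\vee\tau/s)^{2\delta}(s+m)^{-1}[f]_\tau^2 .
\]
The range $s\le\tau$ thus contributes at most
\[
C[f]_\tau^2\int_0^\infty\frac{(\tau/s)^{2\delta}}{s+\ell+m}\,\dd s=C\Bigl(\frac\tau{\ell+m}\Bigr)^{2\delta}[f]_\tau^2 .
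\]
The range $s\ge\tau$ contributes at most $C[f]_\tau^2\int_\tau^1\e^{-2s/\theta}s^{-1}\,\dd s$, which gives the logarithm.
\end{proof}

Next we record Kato's inequality. It requires no smallness, and it holds on any finite time interval.

\begin{lem}\label{lem:kato}
Let $b$ be bounded and $\|g\|<\infty$. Suppose that $\sup_x\E|w_s(x)|^2<\infty$ and that, from time $s$ on,
\[
\dd w=(\tfrac12\Delta w-\theta^{-1}w+g)\,\dd t+bw\,\dd V .
\]
Then for $\ell>0$, $t\ge s$ and $x\in\R^d$, almost surely,
\[
\G_\ell w_t^\pm(x)\le\e^{-(t-s)/\theta}\G_{\ell+t-s}w_s^\pm(x)+\int_s^t\e^{-(t-s')/\theta}\G_{\ell+t-s'}\bigl[g^\pm_{s'}\,\dd s'+b_{s'}w^\pm_{s'}\,\dd V_{s'}\bigr](x).
\]
Adding the two inequalities gives the same bound for $|w|$ and $|g|$.
\end{lem}

\begin{proof}
After multiplying by $\e^{t/\theta}$ and changing sign, it suffices to treat $w^+$ with $\theta=\infty$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[1,\infty)$. Put $\chi_n(v)=\chi(nv)/n$.

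For $\eta>0$, the field $w^\eta=\G_\eta w$ is smooth in space and is a semimartingale at each point. Its quadratic variation rate is at most $Cm^{-1}(\G_\eta|bw|)^2$. Apply It\^o's formula to $\chi_n(w^\eta)$, use $\chi_n'(w^\eta)\Delta w^\eta\le\Delta\chi_n(w^\eta)$ and $0\le\chi_n'\le1$, and integrate against $G_{\ell+t-s'}(x-\cdot)$.

As $\eta\downarrow0$, the mollified fields converge in $L^2$ with Gaussian weights. Since $R^V$ is bounded, the stochastic integrals converge as well. What remains of the It\^o correction is bounded by a constant, depending on $m$ and $b$, times $\sup_vv^2\chi_n''(v)\le C/n$. Letting $n\to\infty$ proves the claim.
\end{proof}

Let $u$ and $u'$ solve \eqref{eq:main} with the same $\sigma$ and the same noise $V$. Then $w=u-u'$ satisfies
\begin{equation}\label{eq:linear}
\dd w=\tfrac12\Delta w\,\dd t+bw\,\dd V,\qquad|b|\le\Lip(\sigma),
\end{equation}
with $b=(\sigma(u)-\sigma(u'))/w$, and $b=0$ where $w=0$. Taking expectations in Lemma~\ref{lem:kato} gives
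\begin{equation}\label{eq:contraction}
\E(u_t-u_t')^\pm\le\G_t\E(u_0-u_0')^\pm .
\end{equation}
Every zero $z$ of $\sigma$ is a constant solution, so this applies to $w=u-z$. In particular, $\E|u_t(x)|$ is bounded uniformly in $t$, $x$ and the noise scale.

\begin{prop}\label{prop:moment}
Let $w$ solve \eqref{eq:linear}, with a noise of scale $m$, $|b|\le\lambda$ and $|w_0|\le M$. Then
\[
\bigl\|\G_\ell|w|\bigr\|_{4,\infty}\le CM\ell^{-\delta}\qquad\text{for }\ell\in(0,1].
\]
\end{prop}

\begin{proof}
Lemma~\ref{lem:kato} gives
\begin{equation}\label{eq:katoM}
0\le\G_\ell|w|\le M+\G_\ell I_\infty(b|w|).
\end{equation}
By Lemma~\ref{lem:conv}(a) with $\tau=1$, we get $[w]_1\le M+C\lambda[w]_1$, where $[\cdot]_1$ is built from $\|\cdot\|_{4,\infty}$. We take $\lambda$ so small that $C\lambda\le\frac12$.
\end{proof}

\section{The smoothing estimate}\label{sec:smoothing}

Throughout this section we fix a noise $V$ of scale $m$ and a field $b$ with $|b|\le\lambda$. No constant depends on $m$ or $b$. For $\theta\in(0,1]$ and $\|g\|<\infty$, let $\RR_\theta g$ be the solution of
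\[
\dd w=\bigl(\tfrac12\Delta w+\theta^{-1}(g-w)\bigr)\,\dd t+bw\,\dd V,\qquad w_0=0 .
\]
The map $\RR_\theta$ is linear. In mild form,
\[
w=\RR^0_\theta g+I_\theta(bw),\qquad\text{where}\qquad\RR_\theta^0g(t)=\theta^{-1}\int_0^t\e^{-s/\theta}\G_sg_{t-s}\,\dd s .
\]
Comparing the equations gives the resolvent identity: for $\tau\le\theta$,
\begin{equation}\label{eq:resolvent}
\RR_\theta g=(\tau/\theta)\RR_\tau g+\RR_\tau\bigl((1-\tau/\theta)\RR_\theta g\bigr).
\end{equation}

\begin{lem}\label{lem:bounded}
There is a constant $C_1$ such that, for all $\theta\in(0,1]$ and $\ell>0$,
\[
[\RR_\theta g]_\theta\le2[g]_\theta\qquad\text{and}\qquad\|\RR^0_\theta(1-\G_\ell)g\|\le C_1(\ell/\theta)^{1/2}[g]_\theta .
\]
\end{lem}

\begin{proof}
Let $w=\RR_\theta g$. By Lemma~\ref{lem:kato}, $\G_\ell|w|\le\RR^0_\theta\G_\ell|g|+\G_\ell I_\theta(b|w|)$. The operator $\RR_\theta^0$ is a contraction for $\|\cdot\|$. Lemma~\ref{lem:conv} with $\tau=\theta$ thus gives $[w]_\theta\le[g]_\theta+C\lambda[w]_\theta$, and the first bound follows.

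For the second bound, we have
\[
\|(\G_s-\G_{s+\ell})g\|\le\|G_{s/2}-G_{s/2+\ell}\|_{L^1}\bigl\|\G_{s/2}|g|\bigr\|\le C(\ell/s)^{1/2}(1\vee\theta/s)^\delta[g]_\theta .
\]
Integrate this against $\theta^{-1}\e^{-s/\theta}\,\dd s$.
\end{proof}

We now fix $K=4^{100}$, so that $K^\delta=4$. We also fix $\eps\in(0,1)$ with $8C_1\eps^{1/2}\le\frac14$. The main estimate is the following.

\begin{prop}\label{prop:smoothing}
If $\lambda$ is small enough, then for every $\tau\in(0,1]$ and every $g$,
\begin{equation}\label{eq:smoothing}
[\RR_\tau g]_\tau\le\tfrac12[g]_\tau+2\|\G_{\eps\tau}g\| .
\end{equation}
\end{prop}

The point is that the last term has no absolute value inside the heat semigroup. We first isolate the step that leads from one scale to the next.

\begin{lem}\label{lem:step}
Suppose that \eqref{eq:smoothing} holds at the scale $\tau$, and that $\tau\le\theta\wedge1\le K\tau$. Suppose that $\|w\|<\infty$ and that $w$ has the two representations
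\[
w=y+\RR_\tau(cw)\qquad\text{and}\qquad w=h+I_\theta(bw),
\]
where $c\in[0,1]$ is a constant. If $\lambda$ is small enough, then
\[
[w]_{\theta\wedge1}\le[w]_\tau\le4[y]_\tau+8\|\G_{\eps\tau}h\| .
\]
\end{lem}

\begin{proof}
The first representation and \eqref{eq:smoothing} give
\[
[w]_\tau\le[y]_\tau+\tfrac12[w]_\tau+2\|\G_{\eps\tau}w\| .
\]
The second representation and Lemma~\ref{lem:conv} give
\[
\|\G_{\eps\tau}w\|\le\|\G_{\eps\tau}h\|+C\lambda\bigl(\eps^{-\delta}+(\log\e K)^{1/2}\bigr)[w]_\tau .
\]
Choose $\lambda$ so that the coefficient of $[w]_\tau$ in the last line is at most $\frac18$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smoothing}]
By Lemma~\ref{lem:bounded}, $[\RR_\theta\G_{\eps\theta}g]_\theta\le2\|\G_{\eps\theta}g\|$. So \eqref{eq:smoothing} holds at the scale $\theta$ as soon as
\begin{equation}\label{eq:goal}
[w]_\theta\le\tfrac12[g]_\theta,\qquad\text{where }w=\RR_\theta g'\text{ and }g'=(1-\G_{\eps\theta})g .
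\end{equation}
Write $w=h+I_\theta(bw)$ with $h=\RR^0_\theta g'$. Lemma~\ref{lem:bounded} gives $\|h\|\le C_1\eps^{1/2}[g]_\theta$.

\emph{Step 1: scales $\theta\le m$.} Lemma~\ref{lem:conv}, with $\ell=0$ and $\tau=\theta$, gives $\|I_\theta(bw)\|\le C\lambda\|w\|$. Hence $[w]_\theta\le\|w\|\le2\|h\|$, which proves \eqref{eq:goal}.

\emph{Step 2: from $\tau$ to $\theta=K\tau\le1$.} Assume \eqref{eq:smoothing} at the scale $\tau$. By \eqref{eq:resolvent}, Lemma~\ref{lem:step} applies with $y=K^{-1}\RR_\tau g'$. Lemma~\ref{lem:bounded} and \eqref{eq:norms} give
\[
[y]_\tau\le4K^{-1}[g]_\tau\le16K^{-1}[g]_\theta .
\]
Therefore $[w]_\theta\le(64K^{-1}+8C_1\eps^{1/2})[g]_\theta\le\frac12[g]_\theta$, which is \eqref{eq:goal}.

Every scale in $(0,1]$ is reached from a scale at most $m$ by finitely many applications of Step 2.
\end{proof}

We draw two consequences. The first is that the response to an oscillating source decays polynomially.

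\begin{prop}\label{prop:decay}
If $\theta=K^n\ell\le1$ for an integer $n\ge0$, then
\[
[\RR_\theta(1-\G_\ell)g]_\theta\le C(\ell/\theta)^{1/2}[g]_\ell .
\]
\end{prop}

\begin{proof}
Call the left side $a_n$. Lemma~\ref{lem:bounded} gives $a_0\le4[g]_\ell$. For $n\ge1$, we combine \eqref{eq:resolvent} and Lemma~\ref{lem:step}, both with $\tau=\theta/K$, with Lemma~\ref{lem:bounded}. This yields
\[
a_n\le4K^{-1}a_{n-1}+8C_1K^{-n/2}[g]_\ell .
\]
Since $4K^{-1/2}\le\frac12$, we conclude that $K^{n/2}a_n\le C[g]_\ell$.
\end{proof}

The second is stability with respect to the noise coefficient and the initial condition.

\begin{prop}\label{prop:stability}
Let $w$ solve $\dd w=\frac12\Delta w\,\dd t+(bw+\zeta)\,\dd V$, with $\|\zeta\|<\infty$ and with deterministic $w_0\in L^\infty$.
\begin{enumerate}
\item[(a)] If $w_0=0$, then $[w]_1\le Cm^{-\delta}\|\zeta\|$.
\item[(b)] If $\zeta=0$, then $[w]_1\le C\tau^{1/4}\|w_0\|_\infty+C\tau^{-\delta}\|\G_\tau w_0\|_\infty$ for all $\tau\in(0,1]$.
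\end{enumerate}
\end{prop}

\begin{proof}
Let $w^\theta$ solve the same problem with the additional drift $-\theta^{-1}w^\theta$, so that $w^\infty=w$. For $\tau\le\theta\wedge1$,
\[
w^\theta=w^\tau+\RR_\tau\bigl((1-\tau/\theta)w^\theta\bigr)\qquad\text{and}\qquad w^\theta=\bigl(\e^{-t/\theta}\G_tw_0+I_\theta\zeta\bigr)+I_\theta(bw^\theta).
\]
Put $\tau_j=K^{-j}$. We apply Lemma~\ref{lem:step} first with $(\tau,\theta)=(1,\infty)$, and then with $(\tau,\theta)=(\tau_j,\tau_{j-1})$ for $1\le j\le n$. In each application $\|\G_{\eps\tau}I_\theta\zeta\|\le C\|\zeta\|$, by Lemma~\ref{lem:conv}. Since $4^n=\tau_n^{-\delta}$, we obtain
\begin{equation}\label{eq:iterated}
[w]_1\le C\tau_n^{-\delta}\bigl([w^{\tau_n}]_{\tau_n}+\|\zeta\|+\|\G_{\eps\tau_n}w_0\|_\infty\bigr).
\end{equation}

For (a), take the smallest $n\ge0$ with $\tau_n\le m$. Lemma~\ref{lem:conv} with $\ell=0$ gives $\|w^{\tau_n}\|\le C\lambda\|w^{\tau_n}\|+C\|\zeta\|$. The claim now follows from \eqref{eq:iterated}.

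For (b), Proposition~\ref{prop:moment} covers the case $\tau>\eps$. Otherwise take the largest $n$ with $\eps\tau_n\ge\tau$. Here $w^{\tau_n}=\e^{-t/\tau_n}w$, so Proposition~\ref{prop:moment} gives $[w^{\tau_n}]_{\tau_n}\le C\tau_n^{1/2-\delta}\|w_0\|_\infty$. Insert this in \eqref{eq:iterated}.
\end{proof}

\section{The effective nonlinearity}\label{sec:effective}

In this section and the next, $u_0$ is a bounded random field that is stationary in space and independent of $\xi$. All the fields we consider are then jointly stationary, and we write
\[
\|f\|_1=\int_0^1\E|f_t(x)|\,\dd t .
\]
We have $\|\G_\ell f\|_1\le\|f\|_1\le[f]_\tau$. We assume \eqref{eq:assumption}, and we often write $u$ for $u^\rho$.

The first result bounds the overlap between the phases on the two sides of a zero.

\begin{prop}\label{prop:overlap}
Let $\Lip(\sigma)\le\lambda$ and $\sigma(z)=0$. For all $\rho,\ell\in(0,1]$,
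\[
\|u^\rho-z\|_1-\|\G_\ell(u^\rho-z)\|_1\le C\ell^{1/4}.
\]
\end{prop}

\begin{proof}
The field $w=u-z$ solves \eqref{eq:linear}. We define $\RR_\theta$ using the coefficient $b$ of that equation. Then $(1-\e^{-t/\theta})w=\RR_\theta w$, that is,
\[
w=\e^{-t/\theta}w+\RR_\theta\G_\ell w+\RR_\theta(1-\G_\ell)w .
\]
Choose $\theta=K^n\ell\in[\ell^{1/4}/K,\ell^{1/4}]$ with $n\ge0$, and estimate the three terms in $\|\cdot\|_1$.

The first is at most $C\theta$, by \eqref{eq:contraction}. The second is at most $\|\G_\ell w\|_1$, by taking expectations in Lemma~\ref{lem:kato}. By Propositions~\ref{prop:decay} and~\ref{prop:moment}, the third is at most
\[
C(\ell/\theta)^{1/2}[w]_\ell\le C\ell^{3/8-\delta}\le C\ell^{1/4}.\qedhere
\]
\end{proof}

The second result explains why only $z_\pm$ and $\beta_\pm$ survive in the limit. It holds for every Lipschitz constant.

\begin{prop}\label{prop:replace}
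We have $\|\sigma(u^\rho)-\sigma_\infty(u^\rho)\|_1\to0$ as $\rho\downarrow0$.
\end{prop}

\begin{proof}
\emph{Step 1: tightness of a quadratic variation.} Fix $t\in[\rho,2]$. For a Borel set $J\subset\R$, write $\sigma_J=\sigma\mathbf 1_J$ and
\[
M^J_s=\int_0^s\G_{t-s'}[\sigma_J(u_{s'})\,\dd W^\rho_{s'}](0),\qquad s\le t .
\]
Let $z$ be a zero of $\sigma$, and apply Lemma~\ref{lem:kato} to $u-z$ at time $s$ with $\ell=t-s$. It shows that the continuous martingales $M^{(z,\infty)}$ and $-M^{(-\infty,z)}$ are bounded below by $-\|u_0-z\|_\infty$. Each is a time-changed Brownian motion, so its quadratic variation is dominated by a Brownian hitting time.

Now let $J$ be a connected component of $\{\sigma\neq0\}$. Then $M^J$ is either one of these martingales, up to sign, or a difference of two of them. Hence
\begin{equation}\label{eq:QVtail}
\PP(\langle M^J\rangle_t>a)\le Ca^{-1/2}\qquad\text{for all }a>0,
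\end{equation}
uniformly in $\rho$ and $t$.

\emph{Step 2: every scale contributes to this quadratic variation.} Put $f=|\sigma_J(u)|\wedge1$. Let $\bar f_{s,\tau}$ be the average of $f_s$ over the ball of radius $\tau^{1/2}$ about the origin. Since $\sigma_J$ has constant sign, \eqref{eq:covlower} gives
\[
\langle M^J\rangle_t\ge cX_t,\qquad\text{where}\qquad X_t=\int_\rho^t\bar f_{t-\tau,\tau}^{\,2}\,\frac{\dd\tau}\tau\le\log\frac2\rho .
\]
By \eqref{eq:QVtail}, $\E X_t\le C(\log(2/\rho))^{1/2}$. Jensen's inequality and stationarity give $\E\bar f_{s,\tau}^{\,2}\ge(\E f_s)^2$. Integrating over $t\in[\rho,2]$, we find
\[
\log\rho^{-1}\int_0^1(\E f_s)^2\,\dd s\le C(\log(2/\rho))^{1/2}.
\]
Thus $\||\sigma_J(u^\rho)|\wedge1\|_1\to0$.

\emph{Step 3: conclusion.} The function $\sigma-\sigma_\infty$ is continuous, vanishes on $\sigma^{-1}(0)$, and is $o(|v|)$ at infinity. For $\eta>0$, the set where $|\sigma-\sigma_\infty|\ge\eta(1+|v|)$ is therefore compact and disjoint from $\sigma^{-1}(0)$. It is covered by finitely many components $J_1,\dots,J_k$ of $\{\sigma\ne0\}$, so
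\[
|\sigma(v)-\sigma_\infty(v)|\le\eta(1+|v|)+C_\eta\sum_{i=1}^k\bigl(|\sigma_{J_i}(v)|\wedge1\bigr).
\]
Since $\|u^\rho\|_1\le C$, the result follows by letting $\rho\downarrow0$ and then $\eta\downarrow0$.
\end{proof}

\section{Turning off the small-scale noise}\label{sec:turnoff}

We assume in this section that $\Lip(\sigma)\le\lambda$, and we fix a zero $z$ of $\sigma$. For $r\in(0,1]$, let $\HH_r$ be the $\sigma$-algebra generated by $u_0$ and the restriction of $\xi$ to $\{\nu>r\}$. Put $\bar u=\E[u^\rho\mid\HH_r]$.

Conditioning an It\^o integral on $\HH_r$ conditions its integrand and replaces $W^\rho$ by $W^{\rho,r}$. Therefore
\begin{equation}\label{eq:ubar}
\dd\bar u=\tfrac12\Delta\bar u\,\dd t+\E[\sigma(u)\mid\HH_r]\,\dd W^{\rho,r},\qquad\bar u_0=u_0 .
\end{equation}
We apply the same operation to \eqref{eq:katoM} with $w=u-z$. Since $W^{\rho,r}$ has scale $r$, Lemma~\ref{lem:conv}(a), Jensen's inequality and Proposition~\ref{prop:moment} bound $\|\G_\ell\E[|u-z|\mid\HH_r]\|_{4,\infty}$ by $Cr^{-\delta}$, uniformly in $\ell$. Letting $\ell\downarrow0$ gives
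\begin{equation}\label{eq:L4}
\bigl\|\E[\,|u-z|\mid\HH_r]\bigr\|_{4,\infty}\le Cr^{-\delta}.
\end{equation}

We first show that local averages of the solution hardly feel the small-scale noise.

\begin{prop}\label{prop:insensitive}
For all $\rho,r,\ell\in(0,1]$, we have $\|\G_\ell(u^\rho-\bar u)\|\le Cr^{1/10}\ell^{-1/8}$.
\end{prop}

\begin{proof}
The constant will depend on $\sigma$ only through $z$ and the bound $\Lip(\sigma)\le\lambda$. By approximation at fixed $\rho$, we may therefore take $\sigma$ smooth with bounded derivatives.

Let $\mathfrak A=[0,1]\times(0,r]\times\R^d$. For $\mathfrak a=(s,\nu,y)\in\mathfrak A$, let $D_{\mathfrak a}$ be the Malliavin derivative with respect to $\xi$. We use the standard description of $D_{\mathfrak a}u$; see for instance \cite{NQ07}. For fixed $\rho$, the norm of $Du_t(x)$ in $L^2(\Omega\times\mathfrak A)$ is bounded in $(t,x)$. We have $D_{\mathfrak a}u_t=0$ for $t<s$. For $t\ge s$, it solves \eqref{eq:linear} with $b=\sigma'(u)$ and with the value $\sigma(u_s)\kappa_{\nu,y}$ at time $s$, where
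\[
\kappa_{\nu,y}=c_d^{1/2}\nu^{d/4-1}(\phi_\rho*G_\nu)(\cdot-y)\le C\nu^{d/4-1}G_{\nu+\rho}(\cdot-y).
\]
The Gaussian Poincar\'e inequality, applied conditionally on $\HH_r$, gives
\begin{equation}\label{eq:poincare}
\E|\G_\ell(u_t-\bar u_t)(x)|^2\le\int_{\mathfrak A}\E\bigl(\G_\ell|D_{\mathfrak a}u_t|(x)\bigr)^2\,\dd\mathfrak a .
\end{equation}
By Lemma~\ref{lem:kato},
\[
\G_\ell|D_{\mathfrak a}u|\le h_{\ell,\mathfrak a}+\G_\ell I_\infty(b|D_{\mathfrak a}u|),\qquad h_{\ell,\mathfrak a}(t)=\mathbf 1_{s\le t}\,\G_{\ell+t-s}\bigl[|\sigma(u_s)|\kappa_{\nu,y}\bigr].
\]
Put $\ell'=\ell+t-s$. By \eqref{eq:gauss} and Proposition~\ref{prop:moment},
\[
\int_{\mathfrak A}\E h_{\ell,\mathfrak a}(t,x)^2\,\dd\mathfrak a\le C\int_\ell^2\int_0^r\frac{\nu^{d/2-2}(\ell'\wedge\nu)^{-2\delta}}{(\ell'+\nu)^{d/2}}\,\dd\nu\,\dd\ell' .
\]
Insert the factor $(r/\nu)^{1/5}\ge1$ and extend the inner integral to $(0,\infty)$. It converges because $\frac15+2\delta<\frac d2-1$, and by scaling it equals $Cr^{1/5}(\ell')^{-6/5-2\delta}$. The right side is thus at most $Cr^{1/5}\ell^{-1/4}$.

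We now use the norms of Lemma~\ref{lem:conv}(b). That lemma gives $[Du]_1\le Cr^{1/10}+C_2\lambda[Du]_1$, where $C_2$ depends only on $d$ and $A$. For small $\lambda$ we get $[Du]_1\le Cr^{1/10}$, and \eqref{eq:poincare} completes the proof.
\end{proof}

Let $v^r$ be the solution of
\begin{equation}\label{eq:vr}
\dd v^r=\tfrac12\Delta v^r\,\dd t+\sigma_\infty(v^r)\,\dd W^{0,r},\qquad v^r_0=u_0 .
\end{equation}
It does not involve $\rho$ or $\phi$, and it involves $\sigma$ only through $\sigma_\infty$.

\begin{prop}\label{prop:compare}
For all $r,\ell\in(0,1]$,
\[
\limsup_{\rho\downarrow0}\|\G_\ell(u^\rho-v^r)\|\le C\ell^{-1/8}r^{1/180}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the error in the averaged equation.} Let $\zeta=\E[\sigma(u)\mid\HH_r]-\sigma_\infty(\bar u)$. Up to an affine function, $\sigma_\infty(v)$ equals $\frac12\beta_+|v-z_+|-\frac12\beta_-|v-z_-|$. Hence
\[
\zeta=\E[(\sigma-\sigma_\infty)(u)\mid\HH_r]+\tfrac12\beta_+\Gamma_+-\tfrac12\beta_-\Gamma_-,\qquad\Gamma_\pm=\E[\,|u-z_\pm|\mid\HH_r]-|\bar u-z_\pm|\ge0 .
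\]
When $z_\pm$ is finite it is a zero of $\sigma$. Propositions~\ref{prop:overlap} and~\ref{prop:insensitive} then give, for any $\ell'\in(0,1]$,
\begin{align*}
\|\Gamma_\pm\|_1&=\|u-z_\pm\|_1-\|\bar u-z_\pm\|_1\\
&\le\|u-z_\pm\|_1-\|\G_{\ell'}(u-z_\pm)\|_1+\|\G_{\ell'}(u-\bar u)\|_1\\
&\le C(\ell')^{1/4}+Cr^{1/10}(\ell')^{-1/8}.
\end{align*}
Taking $\ell'=r^{4/15}$ and using Proposition~\ref{prop:replace}, we obtain $\limsup_{\rho\downarrow0}\|\zeta\|_1\le Cr^{1/15}$.

Both $\sigma$ and $\sigma_\infty$ vanish at $z$ and are $\lambda$-Lipschitz. So $|\zeta|\le2\lambda\E[|u-z|\mid\HH_r]$, and \eqref{eq:L4} gives $\|\zeta\|_{4,\infty}\le Cr^{-\delta}$. By stationarity and H\"older's inequality, $\|\zeta\|\le\|\zeta\|_1^{1/3}\|\zeta\|_{4,\infty}^{2/3}$. Therefore
\begin{equation}\label{eq:zeta}
\limsup_{\rho\downarrow0}\|\zeta\|\le Cr^{1/45-2\delta/3}.
\end{equation}

\emph{Step 2: stability.} Let $v^{\rho,r}$ solve \eqref{eq:vr} with $W^{\rho,r}$ in place of $W^{0,r}$. By \eqref{eq:ubar}, the difference $w=\bar u-v^{\rho,r}$ satisfies
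\[
\dd w=\tfrac12\Delta w\,\dd t+(bw+\zeta)\,\dd W^{\rho,r},\qquad w_0=0,
\]
where $b$ is the difference quotient of $\sigma_\infty$, so that $|b|\le\lambda$. Proposition~\ref{prop:stability}(a) with $m=r$, together with \eqref{eq:zeta}, gives
\[
\limsup_{\rho\downarrow0}\|\G_\ell w\|\le C\ell^{-\delta}r^{1/45-5\delta/3}=C\ell^{-\delta}r^{1/180}.
\]
For fixed $r$, the covariance of $W^{0,r}$ is bounded and continuous. Gr\"onwall's inequality therefore gives $\|v^{\rho,r}-v^r\|\to0$ as $\rho\downarrow0$. We conclude with Proposition~\ref{prop:insensitive} and the triangle inequality.
\end{proof}

\section{Convergence to the limiting equation}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Diffusive rescaling changes $\rho$ and $u_0$, but not $\sigma$ or the law of $W$. We may therefore take $T=1$. Fix a zero $z$ of $\sigma$.

\emph{Step 1: removing stationarity.} For a bounded set $B$, write $\|f\|_B=\int_0^1\int_B\E|f_t(x)|\,\dd x\,\dd t$. We claim that, for every $u_0\in L^\infty$,
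\begin{align}
\lim_{r\downarrow0}\limsup_{\rho\downarrow0}\|\G_\ell(u^\rho-v^r)\|_B&=0\qquad\text{for each }\ell\in(0,1],\label{eq:A}\\
\lim_{\ell\downarrow0}\limsup_{\rho\downarrow0}\|\G_\ell\sigma(u^\rho)-\sigma_\infty(\G_\ell u^\rho)\|_B&=0.\label{eq:B}
\end{align}
For stationary data, \eqref{eq:A} follows from Proposition~\ref{prop:compare}. The field in \eqref{eq:B} equals
\[
\G_\ell(\sigma-\sigma_\infty)(u^\rho)+\tfrac12\beta_+O_+-\tfrac12\beta_-O_-,\qquad O_\pm=\G_\ell|u^\rho-z_\pm|-|\G_\ell(u^\rho-z_\pm)|\ge0 .
\]
So \eqref{eq:B} follows from Propositions~\ref{prop:overlap} and~\ref{prop:replace}.

Next let $u_0$ be periodic, with a period cube $Q\supset B$. If $X$ is uniform on $Q$ and independent of $\xi$, then $u_0(X+\cdot)$ is stationary. By translation invariance, $\|\cdot\|_Q$ for the datum $u_0$ equals $|Q|\,\|\cdot\|_1$ for the datum $u_0(X+\cdot)$. The claims thus hold for periodic data.

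In general, let $u_0^{(n)}$ be the periodic extension of the restriction of $u_0$ to $[-n,n)^d$. By \eqref{eq:contraction}, replacing $u_0$ by $u_0^{(n)}$ changes the norms in \eqref{eq:A} and \eqref{eq:B} by at most $C\sup_{t\le2}\int_B\G_t|u_0-u_0^{(n)}|$. This tends to zero as $n\to\infty$, uniformly in $\rho$, $r$ and $\ell$, which proves the claims.

\emph{Step 2: convergence of averages.} Let $\psi\in C_c^\infty$. The fields $u^\rho$, $\sigma(u^\rho)$ and $v^r$ have uniformly bounded first moments. Replacing $\psi$ by $\G_\ell\psi$ therefore changes their integrals against $\psi$ by at most $C\|\psi-\G_\ell\psi\|_{L^1}$ in $L^1(\Omega)$.

By \eqref{eq:A}, $\G_\ell u^\rho$ is Cauchy for $\|\cdot\|_B$. It follows that $u^\rho(\psi)$ converges in $L^1(\Omega\times[0,1])$, and that $v^r(\psi)$ has the same limit as $r\downarrow0$. In particular, the limit does not depend on $\phi$, and it depends on $\sigma$ only through $\sigma_\infty$. By \eqref{eq:B}, $\sigma(u^\rho)(\psi)$ also converges, to a limit $\Sigma(\psi)$. Proposition~\ref{prop:moment} gives uniform $L^4$ bounds, so both limits hold in $L^2(\Omega\times[0,1])$.

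\emph{Step 3: the stochastic integral.} Fix $\varphi\in C_c^\infty$ and put $F^\rho_{s,\nu}=\G_\nu(\varphi\,\sigma(u^\rho_s))$. With $\check\phi_\rho(x)=\phi_\rho(-x)$, \eqref{eq:xi} gives
\begin{equation}\label{eq:weak}
u^\rho_t(\varphi)=u_0(\varphi)+\frac12\int_0^tu^\rho_s(\Delta\varphi)\,\dd s+c_d^{1/2}\int_0^t\!\!\iint\nu^{d/4-1}(\check\phi_\rho*F^\rho_{s,\nu})(y)\,\xi(\dd s,\dd\nu,\dd y).
\end{equation}
By Step 2, for fixed $(\nu,y)$, $F^\rho_{s,\nu}(y)$ converges to $\Sigma_s(\varphi\,G_\nu(\cdot-y))$ in $L^2(\Omega\times[0,1])$. Since $\varphi$ has compact support, Proposition~\ref{prop:moment} gives
\[
\|F^\rho_{s,\nu}(y)\|_{L^2(\Omega)}\le\begin{cases}C\nu^{-\delta}\e^{-|y|},&\nu\le1,\\ CG_{2\nu}(y),&\nu>1.\end{cases}
\]
The square of this bound is integrable against $\nu^{d/2-2}\,\dd\nu\,\dd y$, so $F^\rho$ converges in $L^2(\dd\PP\,\dd s\,\nu^{d/2-2}\dd\nu\,\dd y)$. Convolution with $\check\phi_\rho$ is a contraction of $L^2(\dd y)$ that converges strongly to the identity. By Doob's inequality, the right side of \eqref{eq:weak} converges in $L^2(\Omega;C[0,1])$. This proves \eqref{eq:convergence}, with limits $u_t(\varphi)$ that satisfy \eqref{eq:limit} with $\Sigma_s$ in place of $\sigma_\infty(u_s)$.

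\emph{Step 4: the limit is measure-valued.} By Lemma~\ref{lem:kato}, the process $\G_{2-t}|u^\rho_t-z|(0)$ is dominated by a nonnegative continuous martingale started from $\|u_0-z\|_\infty$. Also $G_1\le2^{d/2}G_{2-t}$ for $t\le1$. Hence
\[
|(u^\rho_t-z)(\varphi)|\le N^\rho\sup|\varphi/G_1|\qquad\text{for all }t\le1,\qquad\text{where }\PP(N^\rho>a)\le C/a .
\]
Take a countable vector space over $\mathbb Q$ of test functions that is dense in $C_c$. Along a subsequence, $u^\rho_t(\varphi)$ converges almost surely, uniformly in $t$, for every $\varphi$ in this space. By Fatou's lemma, $\liminf N^\rho<\infty$ almost surely along the same subsequence. The Riesz representation theorem now provides a vaguely continuous process of signed measures $u_t$, with $\sup_{t\le1}|u_t|(G_1)<\infty$.

\emph{Step 5: identification of $\Sigma$.} Lower semicontinuity of the total variation gives $\E|u_t|\le C\,\dd x$. Approximating $G_\ell$ in $L^1$ by test functions, we deduce that $\|\G_\ell(u^\rho-u)\|_B\to0$. By \eqref{eq:B},
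\[
\Sigma(\psi)=\lim_{\ell\downarrow0}\int\psi\,\sigma_\infty(\G_\ell u)\,\dd x\qquad\text{in }L^1(\Omega\times[0,1]).
\]
If $\mu$ is a signed measure with $|\mu|(G_1)<\infty$, then $|\G_\ell\mu|\to|\mu|$ vaguely as $\ell\downarrow0$. Indeed, $|\G_\ell\mu|\le\G_\ell|\mu|$ gives one inequality, and lower semicontinuity gives the other. Applying this to $\mu=u_t-z_\pm$ shows that $\Sigma_t(\psi)=\sigma_\infty(u_t)(\psi)$ almost surely, for almost every $t$. This proves \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:properties}]
Rescaling maps $u^\rho$ to a copy of the solution with parameter $\rho/a$ and rescaled initial condition. So (1) follows from \eqref{eq:convergence}.

Before the limit is taken, (2) is \eqref{eq:contraction}. Likewise, (3) follows from Proposition~\ref{prop:stability}(b), because $\int_B|w|\le C\G_1|w|(x)$ when $x$ is the centre of $B$. Both bounds pass to the limit by lower semicontinuity.
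\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nozero}]
Let $s\in[t/2,t]$. By \eqref{eq:covlower} and $\sigma\ge c$, the martingale $s'\mapsto\G_{s-s'}u^\rho_{s'}(x)$ has total quadratic variation at least $q:=c_1\log\rho^{-1}$ for small $\rho$. If we stop it when its quadratic variation reaches $q$, we obtain a Gaussian variable of variance $q$. Hence $\E|u^\rho_s(x)|\ge(2q/\pi)^{1/2}$, and so $\E\sigma(u^\rho_s(x))\ge c_2(\log\rho^{-1})^{1/2}$.

Put $f_s=(\G_{t-s}\varphi)\,\E\sigma(u^\rho_s)$. Since $R^\rho$ is positive definite, It\^o's isometry and Jensen's inequality give
\[
\operatorname{Var}u^\rho_t(\varphi)\ge\int_{t/2}^t\iint R^\rho(x-y)f_s(x)f_s(y)\,\dd x\,\dd y\,\dd s .
\]
By \eqref{eq:covlower}, the right side is at least $c'\log\rho^{-1}$.
\end{proof}

\section{Analysis of nonnegative solutions}\label{sec:MT}

In this section we prove Theorem~\ref{thm:MT}. The argument does not use the smoothing estimate.

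\begin{proof}[Proof of Theorem~\ref{thm:MT}]
Extend $\sigma$ by zero to $(-\infty,0)$. Then \eqref{eq:assumption} holds and $\sigma_\infty(v)=\beta v^+$. By \eqref{eq:contraction}, $u=u^\rho$ is nonnegative. By scaling we may assume that $t\le1$.

Let $Z^\rho$ solve \eqref{eq:main} with $\sigma(v)=\beta v$. The chaos kernels of $Z^\rho_t(\varphi)$ are those of $Z^\beta_t(\varphi)$, convolved with $\check\phi_\rho$ in each space variable. These convolutions are contractions that converge strongly to the identity, so $Z^\rho_t(\varphi)\to Z^\beta_t(\varphi)$ in $L^2(\Omega)$.

Steps 1 and 2 of the proof of Theorem~\ref{thm:main} reduce general data to stationary data using only \eqref{eq:contraction}. It therefore suffices to prove, for stationary $u_0\ge0$ and $\ell>0$, that
\begin{equation}\label{eq:MTgoal}
\|\G_\ell(u^\rho_t-Z^\rho_t)(0)\|_{L^2(\Omega)}\to0 .
\end{equation}

\emph{Step 1: two-point functions.} For a stationary field $f$, put $k_f(s,x)=\E[f_s(0)f_s(x)]$. Write $I$ for $I_\infty$ with the noise $W^\rho$. Then $k_{If}=\Lambda_\rho k_f$, where
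\[
\Lambda_\rho k(s)=\int_0^s\G_{2(s-s')}[R^\rho k(s')]\,\dd s' .
\]
Define $\Lambda_0$ in the same way, with $R^0(x)=|x|^{-2}$. For a bounded function $g\ge0$ of time alone, and $n\ge1$, let
\[
a^\rho_n(g)=\int G_{2\ell}(x)(\Lambda_\rho^ng)(t,x)\,\dd x .
\]
In Fourier variables every factor in this expression is nonnegative, and $\widehat{R^\rho}=|\hat\phi_\rho|^2\widehat{R^0}\le\widehat{R^0}$. Hence $a_n^\rho(g)\le a^0_n(g)$.

Fix $\beta<\beta_1<\gamma<(d-2)/2$. The number $\gamma^{2n}a_n^0(1)$ is the variance of the $n$th chaos of $Z^\gamma_t(G_\ell)$ started from the constant $1$. The convergence of this series for $C_c$ test functions \cite{MT04} extends to $G_\ell$, since $G_\ell$ is dominated by a summable combination of translates of one such function. Thus
\begin{equation}\label{eq:MTbound}
a^0_n(1)\le C\gamma^{-2n}.
\end{equation}

We have $\sigma(v)\le\beta_1v+C$ for $v\geq0$, and $\E u\le C$. So $k_u\le C+\Lambda_\rho(\beta_1^2k_u+C)$. Iterating this gives $k_u\le C\sum_{j\ge0}\beta_1^{2j}\Lambda_\rho^j1$. By \eqref{eq:MTbound},
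\begin{equation}\label{eq:kubound}
\int G_{2\ell}\,\Lambda_\rho^nk_u(t)\le C\sum_{j\ge0}\beta_1^{2j}\gamma^{-2(n+j)}\le C\gamma^{-2n}.
\end{equation}

\emph{Step 2: the error.} Let $\zeta=\sigma(u)-\beta u$. Then $u-Z^\rho=I(\beta(u-Z^\rho)+\zeta)$, so
\[
u-Z^\rho=\sum_{n\ge1}\beta^{n-1}I^n\zeta .
\]
Given $\eta>0$, choose $M$ such that $|\sigma(v)-\beta v|\le\eta v$ for $v>M$. Split $\zeta$ into $\zeta'=\zeta\mathbf 1_{u>M}$ and $\zeta''=\zeta\mathbf 1_{u\le M}$. Then
\[
|k_{\zeta'}|\le\eta^2k_u\qquad\text{and}\qquad|k_{\zeta''}(s,x)|\le g_\rho(s):=\E|\zeta''_s(0)|^2 .
\]
By \eqref{eq:kubound},
\[
\|\G_\ell(u^\rho_t-Z^\rho_t)(0)\|_{L^2(\Omega)}\le\sum_{n\ge1}\beta^{n-1}\bigl(C\eta\gamma^{-n}+a^0_n(g_\rho)^{1/2}\bigr).
\]
The functions $g_\rho$ are uniformly bounded, and they tend to zero in $L^1(0,1)$ by Proposition~\ref{prop:replace}. The functional $a_n^0$ is integration against an integrable function of time, so $a^0_n(g_\rho)\to0$ for each $n$. By \eqref{eq:MTbound} and dominated convergence, the upper limit of the right side is at most $C\eta$. This proves \eqref{eq:MTgoal}.
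\end{proof}

\end{document}
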